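\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
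\newcommand{\oW}{\overline W}
\newcommand{\eps}{\varepsilon}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\lr}{\mathrm{lr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dua}[2]{\langle #1,#2\rangle}

\title{The Hohenberg--Kohn theorem in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hohenberg--Kohn theorem for Coulomb-interacting electrons
in the thermodynamic limit. The external potentials may be periodic or
disordered, and need only lie locally in $L^{3/2}$ in a uniform way.
Nothing is assumed about the density or about a spectral gap. The proof
rests on a unique continuation property for ground-state densities
whose constants depend neither on the number of electrons nor on the
volume. For crystals, it follows that the ground-state energy per
volume is a strictly concave function of the periodic potential, modulo
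constants.
\end{abstract}
\maketitle

\section{Introduction}

The Hohenberg--Kohn theorem~\cite{HK} asserts that the ground-state
density of a system of electrons determines the external potential up
to an additive constant. Lieb~\cite{Lieb} gave the theory its
mathematical form, with potentials in $L^{3/2}+L^\infty$, and observed
that the argument depends on unique continuation; see~\cite{LLS} for a
survey. The theorem of Jerison and Kenig~\cite{JK}, used in the
configuration space of $N$ electrons, asks for potentials in
$L^{3N/2}_\loc$. Garrigue~\cite{G1,G2} lowered the requirement to
$L^p_\loc$ with $p>2$, and Csirik~\cite{Cs} extended this result to
electrons coupled to photons. In these works the number of electrons is
fixed. The hypotheses on the potentials in \cite{G1,G2,Cs} do not
involve $N$, but the estimates do.

A large part of density-functional theory concerns bulk matter, where
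$N$ and the volume tend to infinity together. The thermodynamic limit
of the energy was constructed for jellium by Lieb and
Narnhofer~\cite{LN}, and for crystals by Fefferman~\cite{F} and by
Hainzl, Lewin and Solovej~\cite{HLS}. The Hohenberg--Kohn theorem does
not pass to such a limit by itself. It amounts to strict concavity of
the energy as a function of the potential, and a limit of strictly
concave functions may have flat pieces. Nor does the finite theory
prevent a limiting density from vanishing on an open set, where the
potential could then be raised without effect. Gonze, Ghosez and
Godby~\cite{GGG} pointed out that the statement does need modification
for an infinite insulator if homogeneous electric fields are admitted.
To our knowledge, it has not been proved for an infinitely extended
system of interacting electrons in the continuum, even for smooth
periodic potentials.

In this paper, we prove it for the Coulomb interaction with periodic
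boundary conditions. Theorem~\ref{thm-ucp} is a unique continuation
property for the density that is uniform in the size of the system.
Theorem~\ref{thm-hk} says that a ground state of one potential misses
the ground-state energy of another by an amount proportional to the
volume on which their difference is not locally constant. This
inequality survives the thermodynamic limit, and it covers crystals,
disordered solids and local defects.

As in the density inequalities of M.~and T.~Hoffmann-Ostenhof~\cite{HO},
we regard the ground state as a function of a single electron. It then
solves an equation in three dimensions whose potential $A(x)$ is an
unbounded operator, the energy of the other electrons when the first is
pinned at $x$. There are two difficulties. First, $A(x)$ is not a
perturbation. We keep it in the principal part of a Carleman estimate,
as is done with the radiation energy in \cite[Appendix~A]{Cs}, and we
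use the commutator computation given there. This is possible if
$|\nabla A|\leq\Lambda A$. Second, $\nabla A$ is the unscreened Coulomb
field of arbitrarily many charges, while $\Lambda$ must not depend on
their number. We show by a minimum principle that $A(x)$ is uniformly
bounded below, and obtain the gradient bound as a Harnack inequality.
Related potential-theoretic arguments for classical Coulomb systems
appear in \cite{LRY,Th}. The proofs are in Section~\ref{sec-proofs},
except for the estimates on equations with an operator-valued
potential, which are collected in Appendix~\ref{app-carleman}.

\section{Setting}\label{sec-setting}

Let $L\geq10$ be an integer and $\TT=\RR^3/L\ZZ^3$. We identify
functions on $\TT$ with periodic functions on $\RR^3$. We write
$B_r(x)$ for balls and $Q_x=x+(-\frac12,\frac12)^3$ for unit cubes,
with $B_r=B_r(0)$ and $Q=Q_0$. The Coulomb kernel is defined by
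\[
 -\Delta G=4\pi(\delta-L^{-3}),\qquad \int_\TT G=0.
\]
By scaling, $|G(x)|\leq C|x|^{-1}$ and $|\nabla G(x)|\leq C|x|^{-2}$
uniformly in $L$, where $|x|$ is the distance to the origin in $\TT$.

We fix a number $K\geq1$ and a nondecreasing function $\omega$ on
$(0,1]$ with $\omega(0+)=0$. The positive background is a function
$\nu$ on $\TT$ with
\begin{equation}\label{background}
 K^{-1}\leq\nu\leq K,\qquad \int_\TT\nu=N\in\mathbb N.
\end{equation}
The external potential belongs to the class $\cP$ of real functions on
$\TT$ such that
\begin{equation}\label{potential-class}
 \|v\|_{L^{3/2}(B_r(x))}\leq\omega(r)\qquad(x\in\TT,\ 0<r\leq1).
\end{equation}
We call a constant \emph{uniform} if it depends only on $K$, $\omega$
and explicitly named parameters. In particular, it does not depend on
$L$, $N$, $\nu$ or $v$.

Let $\cV(a,b)$ be the set of real potentials with
\begin{equation}\label{form-bound}
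 \int_\TT|v||u|^2\leq a\int_\TT|\nabla u|^2+b\int_\TT|u|^2
 \qquad(u\in H^1(\TT)).
\end{equation}
By the Sobolev inequality and a partition of unity, for each $a>0$
there is a uniform $b=b(a)$ with $\cP\subset\cV(a,b)$. For
$v\in\cV(a,b)$ with $a<1$, the Hamiltonian
\[
 H_n(v)=\sum_{j=1}^n\bigl(-\Delta_j+v(x_j)-(G*\nu)(x_j)\bigr)
        +\sum_{1\leq i<j\leq n}G(x_i-x_j)
\]
on $\cH_n=\bigwedge^nL^2(\TT,\CC^2)$ is defined by its closed form on
$H^1$ and has compact resolvent. Its lowest eigenvalue is $E_n(v)$, and
we put $\cH_0=\CC$, $H_0=0$. The system of interest is the neutral one,
$H(v)=H_N(v)$ and $E(v)=E_N(v)$. Ground states are normalized and may
be degenerate.

For $\Psi\in\cH_n$, define a function with values in
$\cK=\CC^2\otimes\cH_{n-1}$ by $\psi(x)=\sqrt n\,\Psi(x,\cdot)$. The
density and the spin-summed one-body density matrix are
\[
 \rho(x)=|\psi(x)|^2,\qquad \gamma(x,y)=\dua{\psi(y)}{\psi(x)},
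\]
where $|\cdot|$ is the norm of $\cK$ and inner products are linear in
the second argument. On $\cH_m$, the electrostatic potential at $x$ is
the multiplication operator
\[
 W(x)=\sum_{j=1}^mG(x-x_j)-(G*\nu)(x).
\]
If $\Psi$ is a ground state of $H_n(v)$, then
\begin{equation}\label{one-electron-equation}
 \bigl(-\Delta+v(x)+A_0(x)\bigr)\psi=0,\qquad
 A_0(x)=H_{n-1}(v)+W(x)-E_n(v).
\end{equation}
Here $A_0(x)$ is a closed form on $\cD=\cK\cap H^1$, with values
denoted by $A_0(x)[\xi]$. The equation holds against all test functions
in $H^1(\TT,\cK)\cap L^2(\TT,\cD)$, since the form of $H_n(v)$ commutes
with antisymmetrization.

Finally, we measure the deviation of $f$ from a constant near $x$ by
\[
 \osc_xf=\inf_{c\in\RR}\|f-c\|_{H^{-1}(Q_x)},\qquad H^{-1}=(H^1_0)^*.
\]
For $f\in L^{3/2}_\loc$ this is continuous in $x$, and it vanishes
exactly when $f$ is constant on $Q_x$.

\section{Main results}\label{sec-results}

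Our first result shows that a ground-state density cannot become small
on a set of positive measure as the system grows.

\begin{theorem}[Uniform unique continuation]\label{thm-ucp}
Let $v\in\cP$, and let $\rho$ be the density of a ground state of
$H(v)$.
\begin{enumerate}
\item[(i)] For each $\eps>0$ there is a uniform $\delta>0$ such that
\[
 |\{y\in Q_x:\rho(y)<\delta\}|\leq\eps\qquad\text{for all }x\in\TT.
\]
\item[(ii)] If $\omega(r)=O(r^\sigma)$ for some $\sigma>0$, there is a
uniform $D$ such that
\[
 \int_{B_{2r}(x)}\rho\leq D\int_{B_r(x)}\rho
 \qquad\text{for all }x\in\TT,\ 0<r\leq1.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Hohenberg--Kohn]\label{thm-hk}
For each $\eps>0$ there is a uniform $\kappa>0$ with the following
property. Let $v_1,v_2\in\cP$, and let $\Psi_k$ be a ground state of
$H(v_k)$ with density $\rho_k$. Then
\begin{equation}\label{excess-energy}
 \dua{\Psi_1}{H(v_2)\Psi_1}-E(v_2)
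 \geq\kappa\,|\{x\in\TT:\osc_x(v_1-v_2)\geq\eps\}|.
\end{equation}
Consequently,
\begin{equation}\label{monotonicity}
 \boxed{\int_\TT(v_1-v_2)(\rho_2-\rho_1)
 \geq2\kappa\,|\{x\in\TT:\osc_x(v_1-v_2)\geq\eps\}|.}
\end{equation}
\end{theorem}

Every $\ZZ^3$-periodic $v\in L^{3/2}_\loc$ satisfies
\eqref{potential-class} for some $\omega$. Potentials uniformly locally
in $L^p$, $p>3/2$, satisfy it with $\omega(r)=Cr^{2-3/p}$. Point nuclei
are included as well. Suppose that they have charges in $[1,Z]$ adding
up to $N$, that their mutual distances are bounded below, and that
every ball of radius $\ell$ contains one of them. Let $\nu$ be obtained
by spreading each charge evenly over a ball of radius $\ell$. By
Newton's theorem, the remaining potential satisfies
\eqref{potential-class} with $\omega(r)=Cr$.

If $v_1-v_2$ is a fixed nonzero function of compact support, then
\eqref{monotonicity} shows that the two densities differ on its support
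by an amount that does not tend to zero with the volume. For extended
perturbations we have the following two statements.

\begin{corollary}[Disordered solids]\label{cor-disordered}
Let $L\to\infty$ along any sequence, with $K$ and $\omega$ fixed, and
let $\nu$, $v_k$ and $\rho_k$ be as in Theorem~\ref{thm-hk} for each
$L$. Then
\[
 L^{-3}\int_\TT|\rho_1-\rho_2|\to0
 \quad\Longrightarrow\quad
 L^{-3}\int_\TT\osc_x(v_1-v_2)\,dx\to0.
\]
\end{corollary}

For example, let $v_1-v_2$ be the restriction to $[0,L)^3$ of a typical
realization of a stationary ergodic field. By the ergodic theorem, the
conclusion then says that this field is constant.

\begin{corollary}[Crystals]\label{cor-crystal}
Let $X=L^{3/2}(\RR^3/\ZZ^3,\RR)$ and $\nu=N/L^3$. Let $L\to\infty$,
with $N/L^3$ tending to a positive number. Along a subsequence,
\[
 e(v)=\lim L^{-3}E(v)
\]
exists for all $v\in X$. Every such limit satisfies
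\[
 e\bigl((1-t)v_1+tv_2\bigr)>(1-t)e(v_1)+te(v_2)\qquad(0<t<1)
\]
unless $v_1-v_2$ is constant. In particular, if $v_1$ and $v_2$ have a
common ground-state density, then $v_1-v_2$ is constant.
\end{corollary}

Here a ground-state density for $v$ is any $\rho\in L^3(\RR^3/\ZZ^3)$
such that $e(v')\leq e(v)+\int_Q(v'-v)\rho$ for all $v'\in X$. By the
variational principle, this includes every weak limit of the
cell-averaged densities of states with energy $E(v)+o(L^3)$.

\begin{remark}[What is not claimed]
The constants $\delta$ and $\kappa$ come from compactness and are not
explicit. We do not prove that $e$ is independent of the subsequence,
and none of the results needs this. A potential that grows linearly
across the sample violates \eqref{potential-class}, so there is no
conflict with \cite{GGG}.
\end{remark}

\section{Proofs}\label{sec-proofs}

The letters $C$ and $c$ denote positive uniform constants. In
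Lemmas~\ref{lem-pinning}--\ref{lem-harnack} they depend only on $K$ and
$b$.

\subsection{Preliminaries}

Let $\mu'$ be a bounded radial probability density supported in
$\overline{B_1}$, and put $U_{\mu'}=|\cdot|^{-1}-|\cdot|^{-1}*\mu'$. By
Newton's theorem, $U_{\mu'}$ is supported in $\overline{B_1}$ and
\[
 0\leq U_{\mu'}(x)\leq|x|^{-1},\qquad
 |\nabla U_{\mu'}(x)|\leq h(x):=|x|^{-2}\mathbf 1_{B_1}(x).
\]
Comparing Laplacians and means gives
$G-G*\mu'=U_{\mu'}-L^{-3}\int U_{\mu'}$. Hence, on $\cH_m$ with
$m\leq N+1$,
\begin{equation}\label{newton}
 W(x)-(\mu'*W)(x)=\sum_{j=1}^mU_{\mu'}(x-x_j)+O(K),
\end{equation}
and the gradient in $x$ of the remainder is also $O(K)$.

Let $\mu=|B_1|^{-1}\mathbf 1_{B_1}$ and $\oW=\mu*W$. Then $\oW(z)$ has
mean zero in $z$. If $\Phi\in\cH_m$ is normalized with density
$\rho_\Phi$, then $\dua{\Phi}{\oW(z)\Phi}$ is $C^2$ in $z$, because
$G*\mu\in W^{2,\infty}$, and
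\begin{equation}\label{poisson}
 -\frac1{4\pi}\Delta_z\dua{\Phi}{\oW(z)\Phi}
 =(\mu*\rho_\Phi)(z)-(\mu*\nu)(z)+\frac{N-m}{L^3}.
\end{equation}
We also use the IMS identity: if $\Phi$ is an eigenfunction of one of
our Hamiltonians $H$ with eigenvalue $\lambda$, and $\theta$ is a real
symmetric Lipschitz function of the positions, then
\begin{equation}\label{ims}
 \dua{\theta\Phi}{(H-\lambda)\theta\Phi}=\||\nabla\theta|\Phi\|^2.
\end{equation}

The first lemma says that freezing an electron lowers the energy by at
most a constant.

\begin{lemma}[Pinning an electron]\label{lem-pinning}
Let $v\in\cV(\frac34,b)$ and $1\leq n\leq N+1$. Then
\[
 H_{n-1}(v)+\oW(z)\geq E_n(v)-C\qquad\text{for all }z\in\TT.
\]
\end{lemma}

\begin{proof}
The lowest eigenvalue of the left side is continuous in $z$. After a
translation, it attains its minimum $\lambda$ at $z=0$. Let $\Phi$ be a
corresponding normalized eigenfunction. Then $\dua{\Phi}{\oW(z)\Phi}$
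is minimal at $z=0$, so \eqref{poisson} gives
$(\mu*\rho_\Phi)(0)\leq K$. Thus $\int_{B_1}\rho_\Phi\leq5K$.

Cut $\{\frac12<|x|<1\}$ into $\lceil10K\rceil$ concentric shells of
equal width. One of them, $S$, satisfies $\int_S\rho_\Phi\leq\frac12$.
Choose a real radial $g\in C_c^\infty(S)$ with $\|g\|_2=1$. Choose a
Lipschitz function $\eta:\TT\to[0,1]$ that vanishes on $\supp g$ and
equals one outside $S$. Both can be chosen with bounds depending only
on $K$. Put $\theta=\min_j\eta(x_j)$, with $\theta=1$ if $n=1$. Then
$|\nabla\theta|\leq C$ and $\|\theta\Phi\|^2\geq\frac12$.

Add to $\theta\Phi$ an electron with orbital $g$ and fixed spin, and
antisymmetrize. Since $\theta\Phi$ vanishes whenever one of its
electrons lies in $\supp g$, there are no exchange terms in the norm or
in the energy. The variational principle and \eqref{form-bound} give
\[
 E_n(v)\|\theta\Phi\|^2
 \leq\dua{\theta\Phi}{\bigl(H_{n-1}(v)+(g^2*W)(0)\bigr)\theta\Phi}+C.
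\]
We have $U_\mu-U_{g^2}\leq2\cdot\mathbf 1_{B_1}$, because $g$ is
supported in $|x|\geq\frac12$. So \eqref{newton} gives
\[
 (g^2*W)(0)\leq\oW(0)+2\,\#\{j:x_j\in B_1\}+C.
\]
With \eqref{ims} and the bound on $\int_{B_1}\rho_\Phi$, we obtain
$(E_n(v)-\lambda)\|\theta\Phi\|^2\leq C$. Hence $E_n(v)\leq\lambda+C$.
\end{proof}

Averaging over $z$ gives
\begin{equation}\label{adding-electron}
 E_n(v)\leq E_{n-1}(v)+C.
\end{equation}
Moreover, $U_\mu\geq\frac12$ on $\overline{B_{1/2}}$. By \eqref{newton},
the operator in \eqref{one-electron-equation} therefore satisfies
\begin{equation}\label{pinned-lower-bound}
 A_0(x)\geq\tfrac12\,\#\{j:|x_j-x|\leq\tfrac12\}-C.
\end{equation}

\begin{lemma}[Local bounds]\label{lem-local}
Let $v\in\cV(\frac34,b)$ and $1\leq n\leq N+1$, and let $\Psi$ be a
ground state of $H_n(v)$. Let $\cN_z$ be the number of electrons in
$B_2(z)$. Then, for all $z$,
\[
 \|\cN_z\Psi\|^2\leq C,\qquad
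 \int_{B_2(z)}\bigl(|\psi|^2+|\nabla\psi|^2\bigr)\leq C,\qquad
 \int_{B_2(z)}\bigl|A_0(x)[\psi(x)]\bigr|\,dx\leq C.
\]
\end{lemma}

\begin{proof}
Let $n_z$ be the number of electrons in $B_{1/4}(z)$, and put
$M=\sup_z\dua{\Psi}{n_z\Psi}$, which is finite. Take
$\chi\in C_c^\infty(B_3(z))$ with $0\leq\chi\leq1$ and $\chi=1$ on
$B_2(z)$. Testing \eqref{one-electron-equation} with $\chi^2\psi$ and
using \eqref{form-bound}, we get
\[
 \frac14\int|\nabla(\chi\psi)|^2+\int\chi^2(A_0+C)[\psi]
 \leq C'\int_{B_3(z)}\rho\leq C''M,
\]
with $C$ from \eqref{pinned-lower-bound}. The second integrand on the
left is nonnegative, and its integral is at least
$\frac12\dua{\Psi}{n_z(n_z-1)\Psi}$. Thus $\|n_z\Psi\|^2\leq CM$ for
every $z$. It follows that $M^2\leq CM$, so $M\leq C$. The three bounds
follow, the first by covering $B_2(z)$ with balls of radius $\frac14$.
\end{proof}

Next, the lower bound on $A_0$ improves itself to a bound on the
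Coulomb field.

\begin{lemma}[Harnack inequality]\label{lem-harnack}
Let $v\in\cV(\frac14,b)$ and $1\leq n\leq N+1$. There are constants
$C_0,\Lambda\geq1$, depending only on $K$ and $b$, such that
$A(x)=A_0(x)+C_0$ satisfies $A(x)\geq1$ and
\begin{equation}\label{harnack}
 |\nabla_xA(x)[\xi]|\leq\Lambda A(x)[\xi]\qquad(\xi\in\cD).
\end{equation}
In particular, $A(x)\leq e^{\Lambda|x-y|}A(y)$.
\end{lemma}

\begin{proof}
By Hardy's inequality, there is an absolute constant $c_0>0$ such that
$G$ and $c_0h$ belong to $\cV(\frac14,C)$. Fix $x$. Up to an additive
constant, the operator $A_0(x)-c_0\sum_jh(x-x_j)$ equals $H_{n-1}(v')$,
where
\[
 v'=v+G(x-\cdot)-c_0h(x-\cdot)\in\cV(\tfrac34,b+2C).
\]
Let $\Phi$ be a ground state of $H_{n-1}(v')$. Lemma~\ref{lem-local},
applied to $v'$, and Hardy's inequality give
$(h*\rho_\Phi)(x)\leq C$. Together with \eqref{pinned-lower-bound} for
$v$, this yields
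\[
 \inf\spec\Bigl(A_0(x)-c_0\sum_jh(x-x_j)\Bigr)
 =A_0(x)[\Phi]-c_0(h*\rho_\Phi)(x)\geq-C.
\]
We may therefore choose $C_0$ so that
\begin{equation}\label{hardy-control}
 A(x)\geq1+c_0\sum_jh(x-x_j).
\end{equation}

Let $\xi\in\cD$ be normalized with density $\rho_\xi$, and put
$a(x)=A(x)[\xi]\geq1$. This function is $C^1$, by Hardy's inequality
and continuity of translations in $H^1$. The probability density
$\mu_1(y)=\frac52(1-|y|^2)\mu(y)$ is Lipschitz, and
$|\nabla\mu_1|\leq5\mu$. Differentiating \eqref{newton} with
$\mu'=\mu_1$ and using $a\geq0$, we find
\[
 |\nabla a|\leq|\nabla\mu_1*a|+h*\rho_\xi+C
 \leq5\,\mu*a+h*\rho_\xi+C.
\]
Now $\mu*a\leq a+C$ by \eqref{newton}, and $h*\rho_\xi\leq a/c_0$ by
\eqref{hardy-control}. This proves \eqref{harnack}.
\end{proof}

The last preliminary lemma bounds the potential from both sides and
rules out large empty regions.

\begin{lemma}[Screening]\label{lem-screening}
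Let $v\in\cP$, and let $\Psi$ be a ground state of $H(v)$. There are
uniform constants $C$ and $R_1$ such that, for all $z$,
\[
 \|\oW(z)\Psi\|\leq C,\qquad \int_{B_{R_1}(z)}\rho\geq1.
\]
\end{lemma}

\begin{proof}
We first show that, for $n\in\{N,N+1\}$,
\begin{equation}\label{pinned-hole}
 H_n(v)-\oW(z)\geq E_{n-1}(v)-C.
\end{equation}
After a translation, the lowest eigenvalue of the left side attains its
minimum $\lambda$ at $z=0$. Let $\Psi'$ be a corresponding normalized
eigenfunction, with associated $\psi'$ and $\rho'$. This time
\eqref{poisson} gives $(\mu*\rho')(0)\geq K^{-1}$.

The state $\Psi'$ is a ground state of $H_n(v')$ with $v'=v-G*\mu$, and
$G*\mu$ is bounded. Let $A'(x)$ be the operator of
Lemma~\ref{lem-harnack} for $v'$. Its average over $B_1$ is
\[
 (\mu*A')(0)=H_{n-1}(v)-\lambda+C_0,
\]
and this is at most $e^{2\Lambda}A'(x)$ for $x\in B_1$. Hence, by
Lemma~\ref{lem-local},
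\[
 \bigl(E_{n-1}(v)-\lambda+C_0\bigr)\int_{B_1}\rho'
 \leq e^{2\Lambda}\int_{B_1}A'(x)[\psi'(x)]\,dx\leq C.
\]
This proves \eqref{pinned-hole}.

Averaging \eqref{pinned-hole} over $z$ with $n=N+1$ gives
$E_{N+1}(v)\geq E(v)-C$, and \eqref{adding-electron} gives
$E_{N-1}(v)\geq E(v)-C$. Lemma~\ref{lem-pinning} with $n=N+1$ and
\eqref{pinned-hole} with $n=N$ now show that
\[
 \pm\oW(z)\leq H(v)-E(v)+C.
\]
Take the expectation in $\theta\Psi$, where
$\theta=\max(\pm\oW(z),0)$. By \eqref{ims},
\[
 \dua{\Psi}{\theta^3\Psi}
 \leq\int_\TT|\nabla(G*\mu)(z-x)|^2\rho(x)\,dx
      +C\dua{\Psi}{\theta^2\Psi}.
\]
The integral is bounded, by Lemma~\ref{lem-local} and
$|\nabla(G*\mu)(x)|\leq C(1+|x|)^{-2}$. Young's inequality gives
$\dua{\Psi}{\theta^3\Psi}\leq C$, and the first assertion follows.

In particular, $\dua{\Psi}{\oW(\cdot)\Psi}$ is uniformly bounded on
$\RR^3$. Let $\chi\in C_c^\infty(B_1)$ be nonzero with
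$0\leq\chi\leq1$, and integrate \eqref{poisson} against
$\chi((\cdot-z)/R)$. This gives
$\int_{B_{R+1}(z)}\rho\geq cR^3-CR$, which is at least one for a
uniform $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-ucp}}

From now on $n=N$ and $v\in\cP$. By Lemma~\ref{lem-harnack}, a ground
state satisfies
\[
 (-\Delta+A(x)+V)\psi=0,\qquad V=v-C_0,
\]
under the hypotheses of Appendix~\ref{app-carleman}, with a uniform
$\Lambda$. Put $m_x(r)=\int_{B_r(x)}\rho$.

\begin{lemma}[Doubling]\label{lem-doubling}
The following hold.
\begin{enumerate}
\item[(i)] For each $r>0$ there is a uniform $c(r)>0$ with
$m_x(r)\geq c(r)$ for all $x$.
\item[(ii)] Let $0<\sigma\leq\frac12$, and suppose that $x$ satisfies
\begin{equation}\label{good-centre}
 \int_{B_1(x)}|v(y)|^{3/2}|y-x|^{-\sigma}\,dy\leq M.
\end{equation}
Then $m_x(2r)\leq Dm_x(r)$ for $0<r\leq1$, where $D$ depends only on
$K$, $\omega$, $\sigma$ and $M$.
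\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Proposition~\ref{prop-doubling} with $\sigma=\frac12$
and $r=R/2$. In this case $\beta^{-1/2}$ is bounded on $B_{8R}$ by an
absolute constant. By \eqref{potential-class}, the smallness hypothesis
holds at every center once $R$ is below a uniform threshold. Since
$m_x(8R)\leq C$, we get
\[
 m_x(R/2)\geq c_R\,m_x(R)^{10}\geq c_R\,m_y(R/2)^{10}
 \qquad(|x-y|\leq R/2).
\]
By Lemma~\ref{lem-screening}, within distance $R_1$ of any $x$ there is
a point $y$ with $m_y(R/2)\geq cR^3$. Iterating along the segment from
$y$ to $x$ proves (i).

For (ii), use $\beta^{-1/2}\leq|y-x|^{-\sigma/2}$. By
\eqref{good-centre},
\[
 \int_{B_{8R}(x)}\bigl(|y-x|^{-\sigma/2}|V(y)|\bigr)^{3/2}\,dy
 \leq C(M+1)R^{\sigma/4}.
\]
So Proposition~\ref{prop-doubling} applies for a fixed small $R$ and
all $r\leq R/2$. The ratio $m_x(8R)/m_x(R)$ is bounded by (i) and
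Lemma~\ref{lem-local}. The same two bounds cover $R/2<r\leq1$.
\end{proof}

If $\omega(r)=O(r^\sigma)$, we may assume $\sigma\leq\frac12$. Summing
over dyadic annuli shows that \eqref{good-centre} holds at every point
with a uniform $M$. This proves Theorem~\ref{thm-ucp}(ii).

For a general $\omega$, condition \eqref{good-centre} still holds along
almost every line. This is enough for the next proposition.

\begin{proposition}[Local limits]\label{prop-limits}
Let $\rho_k$ and $\gamma_k$ come from a sequence of ground states, with
arbitrary $L_k$, $\nu_k$ and $v_k$ satisfying \eqref{background} and
\eqref{potential-class}. Along a subsequence, $\rho_k\to\rho$ almost
everywhere on $Q$, and $\gamma_k\to\gamma$ almost everywhere and in
$L^3(Q\times Q)$. Moreover:
\begin{enumerate}
\item[(i)] $\rho>0$ almost everywhere on $Q$.
\item[(ii)] If $f$ is real and measurable, and
$(f(x)-f(y))\gamma(x,y)=0$ almost everywhere on $Q\times Q$, then $f$
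is constant on $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-local}, $\sqrt{\rho_k}$ is bounded in $H^1(Q)$ and
$\gamma_k$ is bounded in $H^1(Q\times Q)$. Since
$|\gamma_k(x,y)|^2\leq\rho_k(x)\rho_k(y)$, the latter is also bounded
in $L^6$. Rellich's theorem gives the convergence.

Fix a coordinate axis, and write $x^\perp$ for the other two
coordinates. For $\zeta\in(-\frac12,\frac12)^2$, put
\[
 M_k(\zeta)=\int_{B_2}|v_k(y)|^{3/2}|y^\perp-\zeta|^{-1/2}\,dy.
\]
The integrals $\int M_k(\zeta)\,d\zeta$ are bounded. By Fatou's lemma,
$\liminf_kM_k(\zeta)<\infty$ for almost every $\zeta$. For such a
$\zeta$, call the segment $\{x\in Q:x^\perp=\zeta\}$ \emph{good}. Along
a subsequence depending on the segment, \eqref{good-centre} holds at
all of its points, with $\sigma=\frac12$ and a single $M$.

By Lemma~\ref{lem-doubling}(ii) and \eqref{potential-class},
Lemma~\ref{lem-nondegenerate} then applies at every point $x$ of the
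segment and for all $r\leq r_1$. Here $r_1$ and the constant of that
lemma depend on the segment, but not on $x$ or $k$. Using
Lemma~\ref{lem-doubling}(i) and Fatou's lemma, we conclude that
\begin{equation}\label{zero-set-fraction}
 |\{\gamma=0\}\cap(B_r(x)\times B_r(x))|\leq\tfrac18|B_r|^2
\end{equation}
whenever $x$ lies on the segment, $r\leq r_1$ and $B_r(x)\subset Q$.

Since $\gamma(x,y)=0$ where $\rho(x)=0$, no point of a good segment is
a density point of $\{\rho=0\}$. This proves (i).

For (ii), let $S=\{x\in Q:f(x)>s\}$ with $s\in\RR$, and put
$\theta_r(x)=|S\cap B_r(x)|/|B_r|$. The kernel $\gamma$ vanishes on
$S\times(Q\setminus S)$. So \eqref{zero-set-fraction} gives
$\theta_r(1-\theta_r)\leq\frac18$, and in particular
$\theta_r\neq\frac12$. Take two Lebesgue points of $\mathbf 1_S$ on the
same good segment. For small $r$, the continuous function
$\theta_r-\frac12$ has no zero between them. Letting $r\to0$ shows that
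$\mathbf 1_S$ has the same value at both points. Thus $\mathbf 1_S$ is
essentially constant on almost every segment parallel to an axis, and
its distributional gradient in $Q$ vanishes. Hence $S$ has measure zero
or one for every $s$, and $f$ is constant.
\end{proof}

Suppose that Theorem~\ref{thm-ucp}(i) fails for some $\eps$. After
translations, there are ground states with
$|\{y\in Q:\rho_k(y)<1/k\}|>\eps$. Then the limit $\rho$ in
Proposition~\ref{prop-limits} vanishes on a set of measure at least
$\eps$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm-hk}}

We lower the energy of $\Psi_1$ in the potential $v_2$ by a one-body
unitary that acts separately in each unit cube. Let $\cT$ be the set of
self-adjoint finite-rank operators on $L^2(Q)$ with range in
$C_c^\infty(Q)$. For $T\in\cT$, define the real number
\[
 J(T,f,\gamma)
 =i\iint_{Q\times Q}\bigl(f(x)-f(y)\bigr)T(x,y)\gamma(y,x)\,dx\,dy.
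\]

\begin{lemma}[First variation]\label{lem-first}
For each $\eps>0$ there are a uniform $\delta>0$ and a finite set
$\cT_\eps\subset\cT$, depending only on $K$, $\omega$ and $\eps$, with
the following property. Let $v_1,v_2\in\cP$ and $f=v_2-v_1$, and let
$\gamma$ come from a ground state of $H(v_1)$. If $\osc_0f\geq\eps$,
then $J(T,f,\gamma)\leq-\delta$ for some $T\in\cT_\eps$.
\end{lemma}

\begin{proof}
Choose $T_1,T_2,\ldots\in\cT$ whose kernels have dense complex span in
$C_0(Q\times Q)$. Suppose that the assertion fails for each $k$ with
$\delta=1/k$ and the set $\{\pm T_1,\ldots,\pm T_k\}$. Then there are
$f_k$ and $\gamma_k$ with $\osc_0f_k\geq\eps$ and
$|J(T_l,f_k,\gamma_k)|\leq1/k$ for $l\leq k$.

Along a subsequence, $f_k\rightharpoonup f$ weakly in $L^{3/2}(Q)$, and
$\gamma_k\to\gamma$ as in Proposition~\ref{prop-limits}. The embedding
$L^{3/2}(Q)\subset H^{-1}(Q)$ is compact, so $\osc_0f\geq\eps$. The
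convergence of $\gamma_k$ in $L^3$ gives $J(T_l,f,\gamma)=0$ for all
$l$. Thus $(f(x)-f(y))\gamma(y,x)=0$ almost everywhere, and $f$ is
constant by Proposition~\ref{prop-limits}(ii). This is a contradiction.
\end{proof}

Let $\cZ\subset(\ZZ/L\ZZ)^3$. For each $z\in\cZ$, let $T_z$ be the
translate to $Q_z$ of an element of $\cT_\eps$, acting trivially on
spin. Put
\[
 T=\sum_{z\in\cZ}T_z,\qquad u_s=e^{isT},\qquad
 \Psi_s=u_s^{\otimes N}\Psi,
\]
where $\Psi$ is a ground state of $H(v_1)$. The map $s\mapsto\Psi_s$ is
smooth with values in $H^1$. Despite the long range of the interaction,
the second derivative of the energy is controlled by the number of
cubes involved.

\begin{lemma}[Second variation]\label{lem-second}
For $v_1,v_2\in\cP$ and $|s|\leq1$,
\[
 \bigl|\partial_s^2\dua{\Psi_s}{H(v_2)\Psi_s}\bigr|\leq C\,\#\cZ,
\]
with a uniform constant $C$ that depends on $\eps$.
\end{lemma}

\begin{proof}
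Fix a radial $\chi\in C_c^\infty(B_1)$ with $0\leq\chi\leq1$ and
$\chi=1$ near zero. Split $G=G_\sr+G_\lr$, where
\[
 G_\lr(x)=\frac{4\pi}{L^3}\sum_{k\in\frac{2\pi}L\ZZ^3\setminus\{0\}}
          \frac{\chi(k)}{|k|^2}e^{ik\cdot x}.
\]
By Poisson summation, $|G_\sr(x)|\leq C|x|^{-1}(1+|x|)^{-4}$. In
particular, $G_\sr*\nu$ is uniformly bounded.

\smallskip
\noindent\textbf{Step 1: The one-body terms.}
The kinetic energy and the potential $\tilde v=v_2-G_\sr*\nu$
contribute
$\int_\TT(|\nabla u_s\psi|^2+\tilde v|u_s\psi|^2)$. The integrand does
not depend on $s$ outside the cubes $Q_z$ with $z\in\cZ$. On each of
these, $u_s\psi$ and its first two derivatives in $s$ are bounded in
$H^1(Q_z,\cK)$, by Lemma~\ref{lem-local}. This gives the required
bound.

\smallskip
\noindent\textbf{Step 2: The short-range interaction.}
Put $T^{(2)}=T\otimes1+1\otimes T$. The second derivative of
$(u_s\otimes u_s)^*G_\sr(u_s\otimes u_s)$ is unitarily conjugate to
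$-[T^{(2)},[T^{(2)},G_\sr]]$. It preserves each block
$L^2(Q_z\times Q_{z'})$, and it vanishes there unless $z\in\cZ$ or
$z'\in\cZ$. The operators $T_z$ map $L^2$ to $L^\infty$, and $G_\sr$ is
locally square integrable. Hence $G_\sr T^{(2)}$ and its adjoint have
norm at most $C(1+|z-z'|)^{-5}$ on this block. By
Lemma~\ref{lem-local}, the contribution is at most
\[
 C\sum_{z\in\cZ}\sum_{z'}(1+|z-z'|)^{-5}\dua{\Psi}{\cN_z\cN_{z'}\Psi}
 \leq C\,\#\cZ.
\]

\smallskip
\noindent\textbf{Step 3: The long-range interaction.}
Let $n_k=\sum_je^{ik\cdot x_j}-\int_\TT e^{ik\cdot x}\nu$. Up to a
constant, the remaining terms contribute $\|\Xi(s)\|^2$, where
$\Xi(s)\in\bigoplus_{k\neq0}\cH_N$ has components
\[
 \Xi_k(s)=\Bigl(\frac{2\pi\chi(k)}{L^3|k|^2}\Bigr)^{1/2}
          (u_s^{\otimes N})^*n_k\,u_s^{\otimes N}\Psi.
\]
On $Q_z$, expand
$e^{ik\cdot x}=e^{ik\cdot z}\sum_\alpha(ik)^\alpha(x-z)^\alpha/\alpha!$.
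The term $\alpha=0$ commutes with $u_s$. Therefore, for $l=1,2$,
\begin{equation}\label{multipoles}
 \partial_s^l(u_s^{\otimes N})^*n_k\,u_s^{\otimes N}\Psi
 =\sum_{\alpha\neq0}\frac{(ik)^\alpha}{\alpha!}
  \sum_{z\in\cZ}e^{ik\cdot z}\xi^l_{z,\alpha}(s).
\end{equation}
Here $\xi^l_{z,\alpha}(s)$ is obtained by applying to $\Psi$ the sum
over all electrons of the operator
$\partial_s^l(u_s^*\mathbf 1_{Q_z}(x-z)^\alpha u_s)$. This operator
acts within $L^2(Q_z)$, with norm bounded independently of $\alpha$.
Thus $\|\xi^l_{z,\alpha}(s)\|\leq C\|\cN_z\Psi\|\leq C$.

On $\supp\chi$ we have $|k^\alpha|\leq|k|$ for $\alpha\neq0$, and
distinct $k$ define distinct characters of $(\ZZ/L\ZZ)^3$. Parseval's
identity on this group gives
\[
 \|\Xi'(s)\|^2+\|\Xi''(s)\|^2\leq C\,\#\cZ,
\]
and hence also $\|\Xi(s)-\Xi(0)\|^2\leq C\,\#\cZ$. In
$\partial_s^2\|\Xi\|^2=2\|\Xi'\|^2+2\Re\dua{\Xi}{\Xi''}$, it remains to
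bound $\dua{\Xi(0)}{\Xi''(s)}$.

Let $W_\lr$ be defined as $W$, with $G_\lr$ in place of $G$. Summing
over $k$ in \eqref{multipoles} gives
\[
 2\dua{\Xi(0)}{\Xi''(s)}
 =\sum_{\alpha\neq0}\frac1{\alpha!}\sum_{z\in\cZ}
   \dua{\partial^\alpha W_\lr(z)\Psi}{\xi^2_{z,\alpha}(s)}.
\]
The function $\hat\mu(k)=\int e^{-ik\cdot x}\mu$ is positive for
$|k|\leq1$. So $W_\lr=\varphi*\oW$, where $\varphi$ is the Schwartz
function on $\RR^3$ with $\hat\varphi=\chi/\hat\mu$. Bernstein's
inequality gives $\|\partial^\alpha\varphi\|_1\leq\|\varphi\|_1$. By
Lemma~\ref{lem-screening}, $\|\partial^\alpha W_\lr(z)\Psi\|\leq C$,
and the last sum is at most $C\,\#\cZ$.
\end{proof}

To prove the theorem, let $f=v_2-v_1$, $\Psi=\Psi_1$ and
$\cZ=\{z\in(\ZZ/L\ZZ)^3:\osc_zf\geq\eps\}$. Choose each $T_z$ by
Lemma~\ref{lem-first}, applied after translating $z$ to the origin.
Since $\dua{\Psi_s}{H(v_1)\Psi_s}$ is minimal at $s=0$,
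\[
 \partial_s\dua{\Psi_s}{H(v_2)\Psi_s}\big|_{s=0}
 =2\Re\int_\TT f\,\dua{\psi}{iT\psi}\leq-\delta\,\#\cZ,
\]
because the integral over $Q_z$ gives the corresponding value of $J$.
Lemma~\ref{lem-second} then shows, for $0\leq s\leq1$, that
\[
 E(v_2)\leq\dua{\Psi_1}{H(v_2)\Psi_1}-(\delta s-Cs^2)\,\#\cZ.
\]
Fix a uniform $s$ with $\kappa=\delta s-Cs^2>0$. The same argument
applies to every shifted lattice $y+\ZZ^3$, and averaging over $y\in Q$
gives \eqref{excess-energy}. Adding the inequality with the indices
exchanged gives \eqref{monotonicity}. \qed

\subsection{Proofs of Corollaries~\ref{cor-disordered}
and~\ref{cor-crystal}}

For Corollary~\ref{cor-disordered}, put $f=v_1-v_2$. By
Lemma~\ref{lem-local}, $\|\sqrt{\rho_k}\|_{H^1(\TT)}^2\leq CL^3$.
Factor $\rho_1-\rho_2$ as a difference of squares, and use
Cauchy--Schwarz, \eqref{form-bound} and
$(\sqrt{\rho_1}-\sqrt{\rho_2})^2\leq|\rho_1-\rho_2|$. For every $a>0$
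this gives
\[
 \int_\TT|f||\rho_1-\rho_2|
 \leq CL^{3/2}\bigl(aL^3+b(a)\|\rho_1-\rho_2\|_1\bigr)^{1/2}.
\]
Thus the left side of \eqref{monotonicity} is $o(L^3)$, and so is
$|\{x:\osc_xf\geq\eps\}|$ for each $\eps>0$. Since $\osc_xf$ is
uniformly bounded, the corollary follows.

For Corollary~\ref{cor-crystal}, note that $|E(v)|\leq CL^3$ for
$v\in\cV(\frac34,b)$. The upper bound follows by iterating
\eqref{adding-electron}. The lower bound follows from
$G\geq G*\mu*\mu-CL^{-3}$, as $G*\mu*\mu$ is bounded and of positive
type. By the Sobolev inequality, one $b$ serves for a whole
neighborhood of any point of $X$. The concave functions $L^{-3}E$ are
therefore locally bounded on $X$, uniformly in $L$, and hence locally
equi-Lipschitz. Since $X$ is separable, a subsequence converges
everywhere.

Let $v_1-v_2$ be nonconstant, and put $v=(1-t)v_1+tv_2$. Choose $K$ and
$\omega$ so that \eqref{background} holds for large $L$ and
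$v_1,v_2,v\in\cP$. The function $\osc_x(v_1-v_2)$ is continuous,
$\ZZ^3$-periodic and not identically zero. If $\Psi$ is a ground state
of $H(v)$, then \eqref{excess-energy} gives
\[
 E(v)=(1-t)\dua{\Psi}{H(v_1)\Psi}+t\dua{\Psi}{H(v_2)\Psi}
 \geq(1-t)E(v_1)+tE(v_2)+cL^3,
\]
with $c>0$ independent of $L$. This proves strict concavity. If $\rho$
were a ground-state density for both $v_1$ and $v_2$, then
$e(v)\leq e(v_k)+\int_Q(v-v_k)\rho$ for $k=1,2$. Combining the two
inequalities would give $e(v)\leq(1-t)e(v_1)+te(v_2)$, a contradiction.
\qed

\appendix
\section{Carleman estimates with an operator-valued potential}
\label{app-carleman}

Let $\cK$ be a separable Hilbert space. Let $A(x)$, $x\in\RR^3$, be
nonnegative closed forms on a common dense domain $\cD\subset\cK$.
Suppose that $A(x)[\xi]$ is $C^1$ in $x$ and satisfies \eqref{harnack}
for some $\Lambda\geq1$. Then
\begin{equation}\label{form-difference}
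 |(A(x)-A(y))[\xi]|\leq(e^{\Lambda|x-y|}-1)A(y)[\xi].
\end{equation}
Put $P=-\Delta+A(x)$. Equations are understood weakly, for functions in
$H^1_\loc(\RR^3,\cK)\cap L^2_\loc(\RR^3,\cD)$.

For $0<\sigma\leq\frac12$ and $0<\varrho<1/(16\Lambda)$, define
\[
 \beta=|x|^\sigma+(\varrho/|x|)^\sigma,\qquad
 \phi=-\log|x|+\beta,\qquad w=e^{\tau\phi},
\]
and $\Omega_k=\{k\varrho<|x|<1/(k\Lambda)\}$. On $\Omega_1$, as
functions of $t=-\log|x|$,
\begin{equation}\label{weight}
 \beta\leq2,\qquad \tfrac12\leq\dot\phi\leq\tfrac32,\qquad
 \ddot\phi=\ddot\beta=\sigma^2\beta.
\end{equation}
The symbol $\lesssim$ allows constants depending only on $\sigma$.

\begin{proposition}[Carleman estimate]\label{prop-carleman}
Let $\tau\geq100$, and let $Pu=f+g$, where $f\in L^2$, $g\in L^{6/5}$,
and $u,f,g$ have compact support in $\Omega_4$. Then
\begin{equation}\label{carleman}
 \|\beta^{1/2}wu\|_6+\tau^{3/4}\|\beta^{1/2}|x|^{-1}wu\|_2
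 \lesssim\tau^{-3/4}\||x|wf\|_2+\|wg\|_{6/5}.
\end{equation}
\end{proposition}

We use the uniform Sobolev inequality of Kenig, Ruiz and
Sogge~\cite{KRS}: there is an absolute constant $C$ such that
\begin{equation}\label{krs}
 \|u\|_6\leq C\|(-\Delta+a\cdot\nabla+z)u\|_{6/5}
\end{equation}
for all $a\in\CC^3$, $z\in\CC$ and scalar Schwartz functions $u$ on
$\RR^3$. The passage from an $L^2$ estimate to an $L^p$ estimate by
local parametrices follows the strategy of Koch and Tataru~\cite{KT}.
The Fourier weights in Step~4 are of the kind used by
Haberman~\cite{Hab}.

\begin{proof}
\noindent\textbf{Step 1: Reduction to finite dimension.}
Let $\cK_n\subset\cD$ be increasing finite-dimensional subspaces with
union dense in $\cD$. Let $\Pi_n$ be the orthogonal projection of $\cK$
onto $\cK_n$. The restrictions of the forms $A(x)$ to $\cK_n$ satisfy
the same hypotheses; call the resulting operator $P_n$. Let $u_n$ be
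the orthogonal projection of $u$ onto $H^1_0(\Omega_4,\cK_n)$ for the
form of $P$. Then $u_n\to u$ in $H^1$ and $P_nu_n=\Pi_n(f+g)$ in
$\Omega_4$. If $\chi\in C_c^\infty(\Omega_4)$ equals one near the
supports of $u$, $f$ and $g$, then
\[
 P_n(\chi u_n)=\Pi_n(f+g)-[\Delta,\chi]u_n,
\]
and the commutator term tends to zero in $L^2$. It therefore suffices
to prove \eqref{carleman} when $\dim\cK<\infty$, with a constant
independent of the dimension. We assume this from now on.

Put $P_w=wPw^{-1}=-(\nabla-\tau\nabla\phi)^2+A$ and
\[
 \|U\|_+^2=\tau^{-1/2}\int
 \bigl(\tau^2|x|^{-2}|U|^2+|\nabla U|^2+A[U]\bigr).
\]
Let $\|\cdot\|_-$ be the dual norm, with test functions compactly
supported in $\RR^3\setminus\{0\}$. Note that
$\|F\|_-\leq\tau^{-3/4}\||x|F\|_2$.

\smallskip
\noindent\textbf{Step 2: The $L^2$ estimate.}
We claim that, for $U\in H^2$ with compact support in $\Omega_1$,
\begin{equation}\label{l2-carleman}
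 \|\beta^{1/2}U\|_+\lesssim\tau^{-3/4}\||x|P_wU\|_2.
\end{equation}
By density we may take $U$ smooth. Write $x=e^{-t}\vartheta$ with
$\vartheta\in\mathbb S^2$, and $y=|x|^{1/2}U$. Then
$|x|^{5/2}P_wU=(S+B)y$, where
\[
 S=-\partial_t^2+\mathcal L(t)-\tau^2\dot\phi^2,\qquad
 B=2\tau\dot\phi\,\partial_t+\tau\ddot\phi,\qquad
 \mathcal L=-\Delta_{\mathbb S^2}+\tfrac14+|x|^2A(x).
\]
In $L^2(dt\,d\vartheta)$, the operator $S$ is symmetric and $B$ is skew
symmetric. As in \cite[Appendix~A]{Cs}, expanding the square gives
\begin{align*}
 \|(S+B)y\|^2={}&\|Sy\|^2+\|By\|^2+4\tau\int\ddot\phi\,|\dot y|^2
 +\int\bigl(4\tau^3\dot\phi^2\ddot\phi-\tau\phi^{(4)}\bigr)|y|^2\\
 &-2\tau\int\dot\phi\,\dua{y}{\dot{\mathcal L}y}.
\end{align*}
Since $\Lambda|x|\leq1$, we have
$\dot{\mathcal L}=-|x|^2(2A+x\cdot\nabla A)\leq0$. So the last term is
nonnegative, and \eqref{weight} gives
\[
 \|Sy\|^2+\tau^3\int\beta|y|^2\lesssim\|(S+B)y\|^2.
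\]
Next, integration by parts gives
\[
 \int\beta\bigl(|\dot y|^2+\dua{y}{\mathcal Ly}\bigr)
 =\Re\dua{Sy}{\beta y}
  +\int\bigl(\tau^2\dot\phi^2\beta+\tfrac12\ddot\beta\bigr)|y|^2.
\]
Multiplying by $\tau$ and combining the two displays, we find
\[
 \tau\int\beta\bigl(\tau^2|y|^2+|\dot y|^2+\dua{y}{\mathcal Ly}\bigr)
 \lesssim\|(S+B)y\|^2.
\]
Since $dx=|x|^3\,dt\,d\vartheta$, this is \eqref{l2-carleman}.

\smallskip
\noindent\textbf{Step 3: Sources in the dual norm.}
For $U\in H^1$ with compact support in $\Omega_2$, we claim that
\begin{equation}\label{dual-carleman}
 \|\beta^{1/2}U\|_+\lesssim\|P_wU\|_-.
\end{equation}
By \eqref{weight}, $|\nabla\phi|\leq\frac32|x|^{-1}$. So the real part
of the form of $P_w+4\tau^2|x|^{-2}$ on $H^1_0(\Omega_1)$ is at least
$\tau^{1/2}\|\cdot\|_+^2$. The Lax--Milgram theorem gives
$Z\in H^1_0(\Omega_1)$ with
\[
 (P_w+4\tau^2|x|^{-2})Z=P_wU\ \text{ in }\Omega_1,\qquad
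 \|Z\|_+\leq\tau^{-1/2}\|P_wU\|_-.
\]
Take $\chi\in C_c^\infty(\Omega_1)$ equal to one on $\Omega_2$, with
$|\nabla^k\chi|\lesssim|x|^{-k}$ for $k\leq2$. Then
\[
 P_w(U-\chi Z)=4\tau^2|x|^{-2}\chi Z-[P_w,\chi]Z.
\]
The right side is in $L^2$, so $U-\chi Z\in H^2$. Moreover,
$\||x|P_w(U-\chi Z)\|_2\lesssim\tau^{5/4}\|Z\|_+$. Applying
\eqref{l2-carleman} to $U-\chi Z$ proves \eqref{dual-carleman}.

\smallskip
\noindent\textbf{Step 4: Constant coefficients.}
In this step functions are scalar. For $\zeta\in\RR^3\setminus\{0\}$
and $a\geq0$, put
\begin{gather*}
 p(\xi)=|\xi|^2-|\zeta|^2+a+2i\zeta\cdot\xi,\qquad
 q(\xi)=\tau^{-1/2}(|\xi|^2+|\zeta|^2+a),\\
 d=q+|p|^2/q,\qquad \eps=\tau^{-1/2}|\zeta|^2.
\end{gather*}
Then $\eps\leq q\leq2\eps+|p|$.

Let $g$ be a Schwartz function with $\hat g/(p-z)\in L^1$. Then
\eqref{krs} gives $\|(p(D)-z)^{-1}g\|_6\lesssim\|g\|_{6/5}$. Indeed, we
may first remove from $\hat g$ a thin slab around the plane
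$\Im p=\Im z$, by a smooth multiplier that is uniformly bounded on
$L^{6/5}$, and then use Fatou's lemma. Now let $k$ be a smooth function
on $\CC$ that tends to zero at infinity, with $\bar\partial k$ bounded
and integrable. The Cauchy--Pompeiu formula
$k(p)=\pi^{-1}\int\bar\partial k(z)(p-z)^{-1}d^2z$ gives
\begin{equation}\label{pompeiu}
 \|k(p(D))g\|_6\lesssim\|\bar\partial k\|_{L^1(\CC)}\|g\|_{6/5}.
\end{equation}
Take for $k$ a nonnegative bump equal to one on $\{|z|\leq s\}$. Then
\[
 \int_{|p|\leq s}|\hat g|^2\lesssim\dua{g}{k(p(D))g}
 \lesssim s\|g\|_{6/5}^2.
\]
Where $|\xi|^2+a\leq3|\zeta|^2$, we have
$d^{-1}\leq4\eps/(\eps^2+|p|^2)$, and we sum the last estimate over
$s=2^j\eps$, $j\geq0$. Elsewhere $d\geq2|p|\geq|\xi|^2$, and we use the
Sobolev inequality. This proves the first of the estimates
\begin{equation}\label{frozen-embedding}
 \|d^{-1/2}\hat g\|_2\lesssim\|g\|_{6/5},\qquad
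 \|U\|_6^2\lesssim\|q^{1/2}\hat U\|_2^2+\|q^{-1/2}p\hat U\|_2^2,
\end{equation}
and the second is its dual.

Finally, let $k(z)=\bar z/(|z|^2+\eps^2)$, for which
$\|\bar\partial k\|_1=\pi$. The bounds on $q$ give
$q|k(p)|^2\lesssim d^{-1}$ and $q^{-1}|pk(p)-1|^2\leq d^{-1}$. By
\eqref{pompeiu} and \eqref{frozen-embedding}, $Y=k(p(D))g$ satisfies
\begin{equation}\label{frozen-parametrix}
 \|Y\|_6+\|q^{1/2}\hat Y\|_2+\|q^{-1/2}(p\hat Y-\hat g)\|_2
 \lesssim\|g\|_{6/5}.
\end{equation}
This extends to all $g\in L^{6/5}$ by density.

\smallskip
\noindent\textbf{Step 5: Patching.}
Cover $\Omega_2$ by balls $B^i$ with centers $x_i\in\Omega_2$ and radii
$\tau^{-1/2}|x_i|$, so that the doubled balls $2B^i$ have bounded
overlap. As $\tau\geq100$, we have $2B^i\subset\Omega_1$, and
$2B^i\Subset\Omega_2$ if $B^i$ meets $\Omega_4$. Choose
$\chi_i\in C_c^\infty(2B^i)$ with $0\leq\chi_i\leq1$, $\chi_i=1$ on
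$B^i$ and $|\nabla\chi_i|\lesssim\tau^{1/2}/|x_i|$. Put
\[
 \zeta_i=\tau\nabla\phi(x_i),\qquad P_i=-(\nabla-\zeta_i)^2+A(x_i).
\]
In an eigenbasis of $A(x_i)$, the operator $P_i$ is a direct sum of
operators $p(D)$ as in Step~4. Let $\|\cdot\|_{\pm,i}$ be the
corresponding norms with Fourier weights $q^{\pm1/2}$. Since
$\frac65<2<6$, Minkowski's inequality extends \eqref{frozen-embedding}
and \eqref{frozen-parametrix} to $\cK$-valued functions, with the same
constants.

On $2B^i$, the integrands of $\|\cdot\|_+$ and $\|\cdot\|_{+,i}$ are
comparable. By \eqref{form-difference},
\[
 |\tau\nabla\phi-\zeta_i|+|\nabla\chi_i|\lesssim\tau^{-1/2}|\zeta_i|,
 \qquad \pm(A-A(x_i))\lesssim\tau^{-1/2}A(x_i)
\]
there. Let $\mathcal R$ be any of the operators $(P_w-P_i)\chi_i$,
$[P_i,\chi_i]$ and $[P_w,\chi_i]$. Writing them as quadratic forms, we
obtain
\begin{equation}\label{local-errors}
 |\dua{\Phi}{\mathcal RU}|\lesssim\|\Phi\|_{+,2B^i}\|U\|_{+,2B^i},
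\end{equation}
where the integrals defining the norms are restricted to $2B^i$.
Bounded overlap gives
$\|\sum_i\chi_i\Phi_i\|_+^2\lesssim\sum_i\|\Phi_i\|_{+,i}^2$. By
duality, $\sum_i\|\chi_iF\|_{-,i}^2\lesssim\|F\|_-^2$.

Let $U\in H^1$ have compact support in $\Omega_2$. Apply the second
estimate in \eqref{frozen-embedding} to $\chi_iU$, and use
\[
 P_i\chi_iU=\chi_iP_wU+[P_w,\chi_i]U-(P_w-P_i)\chi_iU.
\]
Since $\|U\|_6^2\leq\sum_i\|\chi_iU\|_6^2$, summing over $i$ gives
\begin{equation}\label{global-embedding}
 \|U\|_6\lesssim\|U\|_++\|P_wU\|_-.
\end{equation}

Next, write $wg=\sum_ig_i$, where the $g_i$ are the restrictions of
$wg$ to disjoint subsets of the balls $B^i$. Let $Y_i$ be given by
\eqref{frozen-parametrix} for $g_i$, and put $Y=\sum_i\chi_iY_i$. This
function has compact support in $\Omega_2$, and
\[
 P_w\chi_iY_i-g_i
 =(P_w-P_i)\chi_iY_i+[P_i,\chi_i]Y_i+\chi_i(P_iY_i-g_i).
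\]
We have $\sum_i\|g_i\|_{6/5}^2\leq\|wg\|_{6/5}^2$. So
\eqref{local-errors} and bounded overlap give
\begin{equation}\label{global-parametrix}
 \|Y\|_6+\|Y\|_++\|P_wY-wg\|_-\lesssim\|wg\|_{6/5}.
\end{equation}

To conclude, put $U=wu-Y$. Then $\|P_wU\|_-$ is bounded by the right
side of \eqref{carleman}. By \eqref{dual-carleman}, so is
$\|\beta^{1/2}U\|_+$. Since $\beta\leq2$ and
$|\nabla\beta^{1/2}|\leq\beta^{1/2}/|x|$, the product rule gives
\[
 \|P_w(\beta^{1/2}U)\|_-\lesssim\|P_wU\|_-+\|\beta^{1/2}U\|_+.
\]
Now \eqref{global-embedding}, applied to $\beta^{1/2}U$, and
\eqref{global-parametrix} prove \eqref{carleman}.
\end{proof}

For the rest of the appendix, let $V\in L^{3/2}_\loc$ be a real scalar
potential, let $(P+V)\psi=0$, and put $m(r)=\int_{B_r}|\psi|^2$. If
$\|V\|_{L^{3/2}(B_{2r})}$ is below an absolute constant, then testing
with $\chi^2\psi$ and using the Sobolev inequality gives
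\begin{equation}\label{caccioppoli}
 \int_{B_r}\bigl(|\nabla\psi|^2+A[\psi]\bigr)\leq Cr^{-2}m(2r).
\end{equation}
We deduce doubling from the Carleman estimate in the standard way;
compare \cite{DF,Bak}.

\begin{proposition}[Doubling inequality]\label{prop-doubling}
There is $\eps_0=\eps_0(\sigma)>0$ with the following property. Let
$0<2r\leq R\leq1/(20\Lambda)$, and define $\beta$ with
$\varrho=r/20$. If
$\|(1+\beta^{-1/2})V\|_{L^{3/2}(B_{8R})}\leq\eps_0$, then
\[
 m(2r)\,m(R)^9\leq C\,m(r)\,m(8R)^9,
\]
where $C$ depends only on $\sigma$ and $R$.
\end{proposition}

\begin{proof}
We may assume $m(R)>0$. Let $\chi$ be a radial cutoff that equals one
for $r/2\leq|x|\leq2R$ and is supported in $r/4\leq|x|\leq4R$, with
$|\nabla^k\chi|\lesssim|x|^{-k}$ for $k\leq2$. Apply \eqref{carleman}
with $u=\chi\psi$, $f=-[\Delta,\chi]\psi$ and $g=-Vu$. By H\"older's
inequality, $\|wg\|_{6/5}\leq\eps_0\|\beta^{1/2}wu\|_6$, and this term
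is absorbed for small $\eps_0$. Write $w(s)$ for the value of $w$ on
$|x|=s$, a decreasing function on $\Omega_1$. With
\eqref{caccioppoli}, we obtain
\[
 \int_{r<|x|<R}\beta|x|^{-2}w^2|\psi|^2
 \lesssim r^{-2}w(r/4)^2m(r)+R^{-2}w(2R)^2m(8R).
\]
We have $\beta\gtrsim1$ for $r<|x|<2r$, and $\beta\geq|x|^\sigma$
everywhere. Adding the contribution of $B_r$, which is dominated by the
first term on the right, gives
\[
 r^{-2}w(2r)^2m(2r)+R^{\sigma-2}w(R)^2m(R)
 \leq C_1\bigl(r^{-2}w(r/4)^2m(r)+R^{-2}w(2R)^2m(8R)\bigr)
\]
with $C_1=C_1(\sigma)\geq1$. By \eqref{weight},
$w(2R)^2\leq2^{-\tau}w(R)^2$ and $w(r/4)^2\leq2^{9\tau}w(2r)^2$. Choose
$\tau$ by
\[
 2^\tau=2^{100}C_1R^{-\sigma}m(8R)/m(R).
\]
The last term on the right is then absorbed, and
$m(2r)\leq C_12^{9\tau}m(r)$.
\end{proof}

Finally, on a small ball with bounded doubling ratio, the kernel
$\gamma(x,y)=\dua{\psi(y)}{\psi(x)}$ is close to a nonzero analytic
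function.

\begin{lemma}[Nondegeneracy of the kernel]\label{lem-nondegenerate}
For every $D\geq1$ there are $\eps_1,c>0$, depending only on $D$, with
the following property. If $0<m(8r)\leq Dm(r)$ and
$\Lambda r+\|V\|_{L^{3/2}(B_{8r})}\leq\eps_1$, then
\[
 |\{(x,y)\in B_r\times B_r:|\gamma(x,y)|\leq c\,r^{-3}m(r)\}|
 \leq\tfrac18|B_r|^2.
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$ and $m(1)=1$. Then $|\nabla A|\leq\eps_1A$ and
$\|V\|_{L^{3/2}(B_8)}\leq\eps_1$. By \eqref{caccioppoli},
$\int_{B_4}(|\psi|^2+|\nabla\psi|^2+A[\psi])\leq CD$. Let $\psi_0$
solve $(-\Delta+A(0))\psi_0=0$ in $B_4$, with
$\psi_0-\psi\in H^1_0(B_4,\cK)\cap L^2(B_4,\cD)$. Test the difference
of the two equations with $\psi_0-\psi$. By \eqref{form-difference} and
the Sobolev inequality,
\[
 \|\psi_0-\psi\|_{H^1(B_4)}\leq C\eps_1\sqrt D.
\]
In particular, $\|\psi_0\|_{L^2(B_1)}\geq\frac12$ for small $\eps_1$.

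By the spectral theorem,
$\tilde\psi(x,s)=\cos(s\sqrt{A(0)})\psi_0(x)$ is harmonic on
$B_4\times\RR$, and $|\tilde\psi(x,s)|\leq|\psi_0(x)|$. By the mean
value property, it is bounded by $C\sqrt D$ on $B_3\times\RR$. Hence
\[
 k(x,s,y,s')=\dua{\tilde\psi(y,s')}{\tilde\psi(x,s)}
\]
is harmonic on $(B_3\times\RR)^2$, and
\[
 |k|\leq CD,\qquad \Re\int_{B_1}k(x,0,x,0)\,dx\geq\tfrac14.
\]
The harmonic functions satisfying these two bounds form a compact
family for locally uniform convergence. For each member,
$k_0(x,y)=k(x,0,y,0)$ is real analytic and not identically zero, so its
zero set is null. By compactness, there is $c=c(D)>0$ such that
\[
 |\{(x,y)\in B_1\times B_1:|k_0(x,y)|\leq2c\}|\leq\tfrac1{16}|B_1|^2
\]
for the whole family. Since
$\|\gamma-k_0\|_{L^2(B_1\times B_1)}\leq C\eps_1D$, Chebyshev's
inequality completes the proof for small $\eps_1$.
\end{proof}

\end{document}
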